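# Large-time convergence for Hamilton–Jacobi equations and systems fails only in infinite codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study coercive Hamilton–Jacobi equations and weakly coupled systems on the torus, with no convexity assumption. We prove that the Hamiltonians for which some solution fails to converge as $t\to\infty$ form a set of infinite codimension. Convergence therefore holds for generic Hamiltonians in every smoothness class, almost surely under random perturbation, and for all members of a generic finite-parameter family. For a single equation with any continuous coercive $H$, all solutions of $u_t+e^{\lambda H(x,Du)}=0$ converge except for countably many $\lambda>0$, and we obtain a sharp averaged decay estimate. For convex systems, one strictly convex equation suffices for convergence.

## 1. Introduction

Fix $n,m\ge1$ and consider viscosity solutions of
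$$
\partial_tu_i+H_i(x,Du_i)+(B(x)u)_i=0\quad\text{in }\mathbb T^n\times(0,\infty),\qquad i=1,\dots,m. \tag{1}
$$
The matrix $B=(b_{ij})$ is fixed throughout. It is continuous, its rows sum to zero, and $b_{ij}\le0$ for $i\ne j$. It is irreducible at each $x$: for every nonempty proper set $I$ of indices there are $i\in I$ and $j\notin I$ with $b_{ij}(x)\neq0$. The case $m=1$, $B=0$ is the single equation.

Let $\mathcal C=C(\mathbb T^n\times\mathbb R^n;\mathbb R^m)$, with the topology of locally uniform convergence given by the seminorms
$$\|K\|_R=\max_{i,\;x,\;|p|\le R}|K_i(x,p)|.$$
We call $H\in\mathcal C$ *coercive* if $\min_{i,x}H_i(x,p)\to\infty$ as $|p|\to\infty$. In that case there is a unique constant $c=c(H)$ for which
$$
H_i(x,Dv_i)+(Bv)_i=c\quad\text{in }\mathbb T^n,\qquad i=1,\dots,m, \tag{2}
$$
has a solution [15, 19]. We call a coercive $H$ **convergent** if, for every continuous initial datum, $u(\cdot,t)+ct$ converges uniformly to a solution of (2). Let $\mathcal N$ be the set of coercive Hamiltonians that are not convergent.

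Mitake and Tran [16] posed the convergence problem for (1) with general Hamiltonians and solved three special cases. Coercivity alone is not enough, as the example of Barles and Souganidis [3] shows: if $H_i=|p+e_1|$ for all $i$ and $\delta$ is small, then $u_i=\delta\sin2\pi(x_1-t)-t$ is a solution. The question is how large $\mathcal N$ is.

### Previous results

For a single equation, Namah and Roquejoffre [18] proved convergence for convex Hamiltonians of eikonal type. Fathi [12] treated Tonelli Hamiltonians, and Davini and Siconolfi [10] continuous strictly convex ones. Barles and Souganidis [3] allowed nonconvex $H$. When $c=0$, their basic condition is that for each small $\eta>0$ there is $\psi_\eta>0$ such that
$$
H(x,q)\le0,\ \ H(x,p+q)\ge\eta\ \Longrightarrow\ \mu H(x,q+p/\mu)\ge H(x,p+q)+\psi_\eta(1-\mu)\quad(0<\mu\le1).
$$
Variants and refinements are given in [1, 2]. Tran [22] recently treated nonconvex equations under additional assumptions. Panov [20] treated $x$-independent Hamiltonians that are either convex or one-dimensional.

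For systems, the first results are [16] and [7]. When all the $H_i$ are strictly convex and $B$ is constant, convergence was proved, under various further hypotheses, in [17, 19, 6]. Nguyen [19] also extended the Barles–Souganidis condition to systems.

Such structural conditions exclude open sets of Hamiltonians. For example, the displayed condition fails on a $C^2$-neighbourhood of $p+p^2\cos2\pi x+p^4$. To my knowledge, it was not known whether convergent Hamiltonians are even dense, for a single equation or for systems.

### New results

Let $E\subset\mathcal C$ be a linear subspace. A nonempty set $\mathcal S\subset\mathcal C$ is **$k$-thin along $E$** if there are $R>0$ and a linear map $A:\mathbb R^k\to E$ such that
$$
\|H'-H-A\xi\|_R\ge|\xi|\qquad\text{for all }H,H'\in\mathcal S,\ \xi\in\mathbb R^k. \tag{3}
$$
Taking $H'=H$ shows that $A$ is injective. Write each $H\in\mathcal S$ as $Y+A\xi$, with $Y$ in a fixed closed complement of $A\mathbb R^k$. Then (3) makes $\xi$ a Lipschitz function of $Y$. So $\mathcal S$ lies in a Lipschitz graph of codimension $k$.

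**Theorem A.** *Let $E$ be any dense linear subspace of $\mathcal C$. For every $k\ge1$, the set $\mathcal N$ is contained in a countable union of closed sets that are $k$-thin along $E$.*

**Corollary B.** *Let $H\in\mathcal C$ be coercive.*

*(a) Let $E$ be a Fréchet space of bounded functions, continuously and densely included in $\mathcal C$. Then $H+K$ is convergent for all $K$ in a residual subset of $E$.*

*(b) Let $K_1,K_2,\dots$ be bounded functions with dense span in $\mathcal C$. Let $\zeta_j$ be independent real random variables with densities, such that $\sum|\zeta_j|\sup|K_j|<\infty$ almost surely. Put $K=\sum\zeta_jK_j$. Then $H+K$ is almost surely convergent.*

*(c) Let $(H^\alpha)_{\alpha\in\mathbb R^d}$ be coercive elements of $\mathcal C$, locally Lipschitz in $(\alpha,p)$ uniformly in $x$. Assume that the elements of $E$ in (a), or the functions $K_j$ and almost surely $K$ in (b), are locally Lipschitz in $p$ uniformly in $x$. Then for a residual set of $K$, respectively almost surely, the Hamiltonians*
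$$(H^\alpha+K)(x,P+p),\qquad \alpha\in\mathbb R^d,\ P\in\mathbb R^n,$$
*are all convergent simultaneously.*

In (a) one may take $E=C_b^r$ for $0\le r\le\infty$, or the real-analytic functions with a bounded holomorphic extension to a fixed strip. The parameter $P$ in (c) covers all initial data of the form $P\cdot x$ plus a periodic function.

Perturbing only the potential is not enough. For $n=m=1$, the Hamiltonian $|p+1|+V(x)$ lies in $\mathcal N$ for every small $V$. Indeed, if $v'=\int V-V$, then $v+\delta\sin2\pi(x-t)-(1+\int V)t$ is a solution.

For a single equation there is also an explicit and quantitative statement. Put $\Gamma_\lambda(r)=(e^{\lambda r}-1)/\lambda$ for $\lambda>0$, and $\Gamma_0(r)=r$.

**Theorem C.** *Let $m=1$, let $H$ be coercive, and put $G_\lambda=\Gamma_\lambda(H-c)$.*

*(a) $G_\lambda$ is convergent for all but countably many $\lambda>0$. The same holds for $e^{\lambda H}$ and, if $H>0$, for the powers $H^\lambda$.*

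*(b) Let $u^\lambda$ solve $u_t+G_\lambda(x,Du)=0$ with Lipschitz initial datum $\phi$, and let $v$ solve (2). Then for almost every $(x,t)$,*
$$
\int_0^1\big|H(x,Du^\lambda(x,t))-c\big|^2\,d\lambda\le\frac{2e^{\,c-\min H}\operatorname{osc}(\phi-v)}{t}. \tag{4}
$$

*(c) The order $1/t$ in (4) is optimal. Every countable subset of $(0,1]$ is contained in the exceptional set in (a) for some $H$ with $n=2$.*

The method also improves the known theorem for strictly convex systems.

**Theorem D.** *Let $H$ be coercive, with every $H_i$ convex in $p$. Suppose that for each $x$ at least one of the functions $H_i(x,\cdot)$ is strictly convex. Then $H$ is convergent.*

### Method

The proof of Theorem A has three steps.

1. If convergence fails, there are recurrent solutions that oscillate near one stationary solution $v$, with time derivative much larger than their amplitude (Section 3).
2. Such an oscillation is destroyed by every small perturbation of $H$ in an open cone of directions around $g(H+Bv-c)$, for suitable polynomials $g$ (Section 4).
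3. Hence two Hamiltonians with nearly the same oscillations cannot differ by a small element of these cones. Separability then gives the covering (Section 5).

Several ingredients have precedents. Lemma 1 collects classical facts on contraction semigroups [8, 9] and monotone dynamics. Taking suprema in the range of a monotone retraction is familiar in nonlinear Perron–Frobenius theory [14]. Covering an exceptional set by Lipschitz graphs follows Zajíček [23]; Bernard [5] used such coverings for Mather measures. Comparison with time-rescaled solutions goes back to Bénilan and Crandall [4]. The averaging in (4) is in the spirit of Struwe's monotonicity trick [21].

## 2. The limit dynamics

Let $X=C(\mathbb T^n;\mathbb R^m)$, with the maximum norm $\|\cdot\|$ and the componentwise order. A real number is added to every component. Set
$$\Delta(\phi,\psi)=\max_{i,x}\big(\phi_i(x)-\psi_i(x)\big).$$
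This is the least $a\in\mathbb R$ with $\phi\le\psi+a$, and $\|\phi-\psi\|=\max\{\Delta(\phi,\psi),\Delta(\psi,\phi)\}$.

For coercive $H$ we use the following standard facts, which need no convexity [19, Section 2].

- System (1) has a unique continuous solution for each initial datum in $X$. A subsolution and a supersolution that are ordered at $t=0$ remain ordered.
- Problem (2) has a Lipschitz solution for exactly one constant $c$.
- If the initial datum is Lipschitz, then $u+ct$ is bounded and Lipschitz on $\mathbb T^n\times[0,\infty)$.

Let $T_t\phi=u(\cdot,t)+ct$, where $u$ has initial datum $\phi$. The semigroup $T_t$ preserves order and commutes with adding constants. Hence it increases neither $\Delta$ nor distances. Its common fixed points are the solutions of (2).

Orbits of Lipschitz data are precompact, so by density all orbits are. Since $X$ is separable, a diagonal argument shows that every sequence of maps $T_{s_j}$ has a subsequence converging pointwise on $X$.

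Let $\omega(\phi)$ be the set of limit points of $T_t\phi$ as $t\to\infty$. We call such sets **limit sets**, and denote their union by $\mathcal R$. Each limit set $\Omega$ is nonempty and compact, and $T_t\Omega=\Omega$. Writing $\operatorname{dist}$ for the Hausdorff distance, we have
$$
\operatorname{dist}(\omega(\phi),\omega(\psi))\le\|\phi-\psi\|. \tag{5}
$$
So $H$ is convergent if and only if $\omega(\phi)$ is a single point for a dense set of $\phi$.

**Lemma 1.**

*(a) If $\psi$ belongs to a limit set $\Omega$, then $\omega(\psi)=\Omega$.*

*(b) There are $t_j\to\infty$ such that $\Pi=\lim T_{t_j}$ exists pointwise on $X$, maps $X$ into $\mathcal R$, and is the identity on $\mathcal R$.*

*(c) Each $T_t$ is a bijection of $\mathcal R$ that preserves $\Delta$.*

*(d) If $\phi,\psi$ lie in the same limit set and $\psi\le\phi$, then $\psi=\phi$.*

*Proof.* (a) Let $\Omega=\omega(\phi)$ and $T_{s_j}\phi\to\psi$. Apply (5) to $T_{s_j}\phi$ and $\psi$, noting that $\omega(T_{s_j}\phi)=\Omega$.

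(b) Choose $s_j$ with $s_{j+1}-s_j\to\infty$ and $T_{s_j}\to Q$ pointwise. Let $(t_j)$ be a subsequence of the differences $s_{j+1}-s_j$ along which $T_{t_j}$ has a pointwise limit $\Pi$. Then $\Pi\phi\in\omega(\phi)$. Moreover,
$$\|T_{s_{j+1}-s_j}Q\phi-T_{s_{j+1}}\phi\|\le\|Q\phi-T_{s_j}\phi\|\to0,$$
so $\Pi Q\phi=Q\phi$. The map $\Pi$ is continuous and commutes with $T_t$. It therefore fixes every point of $\omega(Q\phi)=\omega(\phi)$.

(c) For $\phi,\psi\in\mathcal R$, the function $t\mapsto\Delta(T_t\phi,T_t\psi)$ is nonincreasing, and it tends to $\Delta(\phi,\psi)$ along $t_j$. So it is constant. This gives injectivity, and surjectivity follows from $T_t\Omega=\Omega$.

(d) By (a), some pointwise limit $Q$ of maps $T_{r_j}$ satisfies $Q\phi=\psi$. This map preserves order and sends the limit set isometrically into itself. The iterates $Q^j\phi$ decrease in a compact set, so they converge. But $\|Q^{j+1}\phi-Q^j\phi\|=\|\psi-\phi\|$ for all $j$. Hence $\psi=\phi$. ∎

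By (c), $T_t$ extends to a group of isometries of $\mathcal R$, indexed by $t\in\mathbb R$, which preserves each limit set. Define the **speed** of a limit set by
$$L(\Omega)=\sup_{s\ne0}\frac{\|T_s\phi-\phi\|}{|s|},\qquad\phi\in\Omega.$$
By (a) and (c), it does not depend on $\phi$. It is positive unless $\Omega$ is a single point, and it is finite for limit sets of Lipschitz data.

## 3. Non-convergence produces small, fast oscillations

Given a solution $v$ of (2), put
$$h_i(x,p)=H_i(x,p)+(Bv)_i(x)-c.$$
Then $h_i(x,Dv_i)=0$, and $u(\cdot,t)=T_t\phi$ solves
$$
\partial_tu_i+h_i(x,Du_i)+(B(u-v))_i=0. \tag{6}
$$
Call a limit set $\Omega$ **fast** (relative to $v$) if its speed $L$ satisfies
$$0<L\le1\qquad\text{and}\qquad\|B(\phi-v)\|\le L/4\ \text{ for all }\phi\in\Omega.$$

Fix $R$ such that $h_i(x,p)>2$ whenever $|p|>R$. Let $\Omega$ be fast and $u(\cdot,t)=T_t\phi$ with $\phi\in\Omega$. Every superdifferential $(p,q)$ of $u_i$ in the variables $(x,t)$ has $|q|\le L$. By (6) it satisfies $h_i(x,p)\le5/4$, so $|p|\le R$. Hence $u$ is $R$-Lipschitz in $x$, and the same argument applies to $v$. Thus every subdifferential or superdifferential $(p,q)$ of $u_i$ satisfies
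$$
|p|\le R,\qquad|q|\le L,\qquad|z|\le L/4,\quad\text{where }z=(B(u-v))_i. \tag{7}
$$

**Lemma 2.** *If $H\in\mathcal N$, there is a solution $v$ of (2) relative to which there are fast limit sets of arbitrarily small speed.*

*Proof.* It suffices to find $v$ and, for each $\rho\in(0,1)$, a limit set $\Omega$ with
$$
0<L(\Omega)\le\rho,\qquad\|\phi-v\|\le\rho L(\Omega)\quad(\phi\in\Omega). \tag{8}
$$
By (5), some Lipschitz datum has a limit set $\Sigma$ with more than one point. Then $0<L(\Sigma)<\infty$.

*Step 1: a family of recurrent points.* For $f\in C(\Sigma;\mathbb R)$ define
$$U(f)=\Pi\Big(\max_{\phi\in\Sigma}\big(\phi-f(\phi)\big)\Big)\in\mathcal R.$$
The maximum is taken pointwise and componentwise. It belongs to $X$ because $\Sigma$ is compact.

The map $\Pi$ preserves order and fixes $\mathcal R$, which is closed under adding constants. Hence
$$
U(f)\ge\phi-f(\phi)\qquad(\phi\in\Sigma). \tag{9}
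$$
For the same reason, any element of $\mathcal R$ lying above all the functions $\phi-f(\phi)$ lies above $U(f)$. Therefore
$$
\Delta(U(f),\psi)=\max_{\phi\in\Sigma}\big(\Delta(\phi,\psi)-f(\phi)\big)\qquad(\psi\in\mathcal R). \tag{10}
$$
By (10) and Lemma 1(c),
$$\Delta(T_rU(f),\psi)=\Delta(U(f),T_{-r}\psi)=\max_{\phi\in\Sigma}\big(\Delta(T_r\phi,\psi)-f(\phi)\big)=\Delta(U(f\circ T_{-r}),\psi).$$
Taking $\psi=T_rU(f)$, and then $\psi=U(f\circ T_{-r})$, gives the first relation below. The second holds because $\Pi$ is nonexpansive:
$$
T_rU(f)=U(f\circ T_{-r}),\qquad\|U(f)-U(f')\|\le\max_\Sigma|f-f'|. \tag{11}
$$
In particular $v:=U(0)$ is a fixed point of the semigroup, and so solves (2).

*Step 2: the choice of $f$.* Fix $\chi\in\Sigma$ and put
$$a_*=\max_{\phi\in\Sigma}\Delta(\phi,\chi),\qquad\sigma(\phi)=a_*-\Delta(\phi,\chi)\ge0.$$
By Lemma 1(d), $a_*>0$. So $Z=\{\sigma=0\}$ is a nonempty closed subset of $\Sigma$ that does not contain $\chi$.

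There exist $\phi_0\in Z$ and $s\in(0,\rho]$ with $\sigma(T_s\phi_0)>0$. Otherwise $Z$ would be forward invariant, and Lemma 1(a) would give $Z=\Sigma$. Set
$$\theta=\min\{1,\rho/L(\Sigma)\},\qquad\delta=\theta\,\sigma(T_s\phi_0)>0,\qquad f=(\delta-\theta\sigma)_+,\qquad\psi=U(f).$$
We have $0\le f\le\delta$, and $f$ is $\theta$-Lipschitz. By (11),
$$
\|\psi-v\|\le\delta,\qquad\|T_r\psi-\psi\|\le\theta L(\Sigma)|r|\le\rho|r|. \tag{12}
$$

Since $\theta\le1$, we have $\sigma+f\ge\delta$. So (10) gives $\Delta(\psi,\chi)\le a_*-\delta$. On the other hand, $f(T_s\phi_0)=0$, so (9) gives $\psi\ge T_s\phi_0$. By Lemma 1(c), $T_{-s}\psi\ge\phi_0$, and hence $\Delta(T_{-s}\psi,\chi)\ge a_*$. It follows that $\|T_{-s}\psi-\psi\|\ge\delta$.

The limit set $\Omega=\omega(\psi)$ contains $\psi$, so $L(\Omega)\ge\delta/s\ge\delta/\rho$. By (12), $L(\Omega)\le\rho$ and $\Omega$ lies within distance $\delta$ of $v$. This proves (8). ∎

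## 4. Perturbations that destroy fast oscillations

For a function $g:\mathbb R\to\mathbb R$, write $g(h)=(g\circ h_1,\dots,g\circ h_m)$.

**Lemma 3.** *Let $H$ be coercive, let $v,h,R$ be as in Section 3, and let $\Omega$ be a fast limit set of speed $L$. Let $g$ be a polynomial with $g(0)=0$ that is either positive on all of $\{0<|r|\le2L\}$ or negative on all of it. Then there is $\eta>0$ with the following property. If $H'$ is coercive, $0<\varepsilon\le\eta$, and*
$$
\|H'-H-\varepsilon g(h)\|_R\le\eta\varepsilon, \tag{13}
$$
*then every limit set $\Omega'$ of $H'$ satisfies $\operatorname{dist}(\Omega,\Omega')>\eta$.*

*Proof.* Suppose first that $g$ is positive, and put
$$\gamma=L^{-1}\min\{g(r):L/4\le|r|\le2L\}>0.$$
Then
$$
aq+\tfrac L2|a|+\varepsilon g(-q-z)\ge0\qquad\text{if }|q|\le L,\ |z|\le L/4,\ |a|\le\gamma\varepsilon. \tag{14}
$$
This is clear when $|q|\le L/2$. Otherwise $L/4\le|q+z|\le2L$, and the last term is at least $\varepsilon\gamma L\ge|aq|$.

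Let $J$ be a compact interval containing $[-2L,2L]$ and all values $h_i(x,p)$ with $|p|\le R$. We take $\eta$ so small that, for $\varepsilon\le\eta$, we have $\gamma\varepsilon<1$ and the map $r\mapsto r+\varepsilon g(r)$ is increasing on $J$. Let $H'$ satisfy (13), with ergodic constant $c'$ and normalized semigroup $T'_t$.

*Step 1: the ergodic constant.* On $J$, the number $r+\varepsilon g(r)$ has the same sign as $r$. Since $v$ is $R$-Lipschitz and solves $h_i(x,Dv_i)=0$, it satisfies
$$c-\eta\varepsilon\le H_i'(x,Dv_i)+(Bv)_i\le c+\eta\varepsilon$$
in the viscosity sense. Compare $v-(c\pm\eta\varepsilon)t$ with the solution for $H'$ starting from $v$, divide by $t$, and let $t\to\infty$. This gives $|c'-c|\le\eta\varepsilon$. Thus
$$
\big|H_i'+(Bv)_i-c'-h_i-\varepsilon g(h_i)\big|\le2\eta\varepsilon\qquad\text{for }|p|\le R. \tag{15}
$$

*Step 2: rescaling time.* Fix $\phi\in\Omega$ and let $u(\cdot,t)=T_t\phi$. For $|a|\le\gamma\varepsilon$ put
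$$w(x,t)=u\big(x,(1+a)t\big)+\big(\tfrac L2|a|+2\eta\varepsilon\big)t.$$
We claim that $w$ is a supersolution of (1) with $H'-c'$ in place of $H$.

A subdifferential of $w_i$ at $(x,t)$ has the form $(p,q')$ with
$$q'=(1+a)q+\tfrac L2|a|+2\eta\varepsilon,$$
where $(p,q)$ is a subdifferential of $u_i$ at $(x,(1+a)t)$. The bounds (7) hold at that point, and $h_i(x,p)\ge-q-z$ by (6). Also $(Bw)_i=(Bv)_i+z$. Using (15), then the monotonicity on $J$, and then (14), we obtain
$$
\begin{aligned}
q'+H_i'(x,p)-c'+(Bw)_i&\ge(1+a)q+\tfrac L2|a|+h_i(x,p)+\varepsilon g(h_i(x,p))+z\\
&\ge aq+\tfrac L2|a|+\varepsilon g(-q-z)\ \ge\ 0.
\end{aligned}
$$
This proves the claim. Comparison, with $s=at$, now gives
$$
T'_t\phi\le T_{t+s}\phi+\tfrac L2|s|+2\eta\varepsilon t\qquad\text{whenever }|s|\le\gamma\varepsilon t. \tag{16}
$$

*Step 3: passing to the limit.* Suppose the lemma is false. Then there are $\eta_j\to0$, $0<\varepsilon_j\le\eta_j$, and coercive $H^j$ satisfying (13) with these parameters, which have limit sets $\Omega_j$ with $\operatorname{dist}(\Omega,\Omega_j)\le\eta_j$. Let $T^j_t$ be their normalized semigroups.

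The point $\phi$ is within $\eta_j$ of the $T^j$-invariant set $\Omega_j$. So for all $t\ge0$, the point $T^j_t\phi$ is within $\eta_j$ of $\Omega_j$, and hence within $2\eta_j$ of $\Omega$.

Put $\tau_j=1/(\varepsilon_j\sqrt{\eta_j})$. Then $\varepsilon_j\tau_j\to\infty$ and $\eta_j\varepsilon_j\tau_j\to0$. Along a subsequence,
$$T^j_{\tau_j}\phi\to\hat\psi\in\Omega,\qquad T_{\tau_j}\phi\to\psi\in\Omega.$$
By (16),
$$\hat\psi\le T_s\psi+\tfrac L2|s|\qquad\text{for every }s\in\mathbb R.$$
The case $s=0$ and Lemma 1(d) give $\hat\psi=\psi$. Hence $\Delta(\psi,T_s\psi)\le\frac L2|s|$ for all $s$. Since $\Delta(T_s\psi,\psi)=\Delta(\psi,T_{-s}\psi)$, we get $\|T_s\psi-\psi\|\le\frac L2|s|$. This says that $L\le L/2$, a contradiction.

If $g$ is negative, define $\gamma$ using $|g|$. Step 1 is unchanged, and (14) becomes $aq-\frac L2|a|+\varepsilon g(-q-z)\le0$. The computation of Step 2, with superdifferentials, shows that $u(x,(1+a)t)-(\frac L2|a|+2\eta\varepsilon)t$ is a subsolution. Step 3 then gives $\hat\psi\ge T_s\psi-\frac L2|s|$ for all $s$, and the same contradiction follows. ∎

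## 5. Proof of Theorem A

Fix $k$. For each $H\in\mathcal N$, use Lemma 2 to choose $v$ and fast limit sets $\Omega_1^H,\Omega_2^H,\dots$ whose speeds tend to zero. Let $h$ and $R$ be as in Section 3. Define a linear map $A_H:\mathbb R^k\to\mathcal C$ by
$$A_H\xi=g_\xi(h),\qquad g_\xi(r)=\xi_1r^2+\xi_2r^4+\dots+\xi_kr^{2k}.$$

**Claim.** *For each $H\in\mathcal N$ there is a positive integer $N=N(H)$ with the following property. If $H'\in\mathcal N$ and $\operatorname{dist}(\Omega_l^H,\Omega_l^{H'})\le1/N$ for all $l\le N$, then*
$$
\|H'-H-A_H\xi\|_N\ge|\xi|/N\qquad\text{for }|\xi|\le1/N. \tag{17}
$$

To prove this, let $e\in\mathbb R^k$ be a unit vector. The polynomial $g_e$ is even and nonzero, so it has a constant strict sign on a punctured neighbourhood of $0$. Lemma 3 therefore applies to $g_e$ and to $\Omega^H_{l(e)}$ for some index $l(e)$. Let $\eta(e)$ be the constant it provides.

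By compactness of the sphere, there is a finite set $F$ of unit vectors such that every unit vector $e'$ satisfies
$$\|A_H(e'-e)\|_R\le\eta(e)/2\quad\text{for some }e\in F.$$
Choose $N\ge R$ with $N\ge l(e)$ and $N\ge2/\eta(e)$ for all $e\in F$.

Suppose that (17) fails for some $\xi$, which is necessarily nonzero. Put $\varepsilon=|\xi|$, and choose $e\in F$ as above for $e'=\xi/\varepsilon$. Then $\varepsilon\le\eta(e)$ and
$$\|H'-H-\varepsilon g_e(h)\|_R\le\varepsilon/N+\varepsilon\eta(e)/2\le\eta(e)\varepsilon.$$
Lemma 3 gives $\operatorname{dist}(\Omega^H_{l(e)},\Omega^{H'}_{l(e)})>\eta(e)>1/N$, contrary to the hypothesis. The claim follows.

Since $\mathcal C$ is separable and metrizable, $E$ contains a countable set $E_0$ that is dense in $\mathcal C$. For each $H\in\mathcal N$, with $N=N(H)$, choose a linear map $A:\mathbb R^k\to E$ that sends the standard basis into $E_0$ and satisfies
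$$
\|(A-A_H)\xi\|_N\le|\xi|/(2N)\qquad(\xi\in\mathbb R^k). \tag{18}
$$
There are only countably many possible pairs $(N,A)$. The nonempty compact subsets of $X$ form a separable space for the Hausdorff distance. We can therefore partition $\mathcal N$ into countably many nonempty sets $\mathcal S$ such that $(N,A)$ is constant on $\mathcal S$, and any $H,H'\in\mathcal S$ satisfy
$$\|H'-H\|_N\le\frac1{4N^2},\qquad\operatorname{dist}(\Omega^H_l,\Omega^{H'}_l)\le\frac1N\quad(l\le N).$$

Let $H,H'\in\mathcal S$. By (17) and (18),
$$\|H'-H-A\xi\|_N\ge|\xi|/(2N)\qquad\text{for }|\xi|\le1/N.$$
Taking $H'=H$ and using homogeneity, we get $\|A\xi\|_N\ge|\xi|/(2N)$ for all $\xi$. So for $|\xi|>1/N$,
$$\|H'-H-A\xi\|_N\ge\frac{|\xi|}{2N}-\frac1{4N^2}\ge\frac{|\xi|}{4N}.$$
Thus (3) holds on $\mathcal S$ with the map $4NA$ and the radius $N$. By continuity it also holds on the closure of $\mathcal S$. ∎

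## 6. Proof of Corollary B

In case (b), let $E$ be the span of the $K_j$. Call $K\in\mathcal C$ *admissible* if it is locally Lipschitz in $p$ uniformly in $x$ when we are proving (c); for (a) and (b), every $K$ is admissible. Call a closed set $\mathcal B\subset\mathcal C$ *negligible* if there is a linear map $A:\mathbb R^k\to E$, for some $k\ge1$, such that
$$\{\xi\in\mathbb R^k:K+A\xi\in\mathcal B\}\ \text{ is Lebesgue null for every admissible }K.$$

*Negligible sets are small.* In the setting of (a), $\mathcal B\cap E$ is closed in $E$. It has empty interior, because an interior point $K$ would give $K+A\xi\in\mathcal B$ for all small $\xi$.

In the setting of (b), write $A\xi=\sum_{j\le N}(M\xi)_jK_j$ for some $N$ and some matrix $M$. Condition on the tail $K^*=\sum_{j>N}\zeta_jK_j$, and let
$$Y=\Big\{y\in\mathbb R^N:K^*+\sum_{j\le N}y_jK_j\in\mathcal B\Big\}.$$
For each $y$ we have $\mathbf 1_Y(y+M\xi)=0$ for almost every $\xi$. Integrating over $y\in\mathbb R^N$ and $\xi\in[0,1]^k$ shows that $Y$ is null. The vector $(\zeta_1,\dots,\zeta_N)$ has a density and is independent of $K^*$. Hence the event $K\in\mathcal B$ has probability zero.

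It remains to cover the exceptional perturbations by countably many negligible sets. Bounded perturbations preserve coercivity, so Theorem A applies to them.

*Parts (a) and (b).* Use Theorem A with $k=1$. For each resulting set $\mathcal S$, inequality (3) shows that $\mathcal S-H$ meets every line $K+A\mathbb R$ at most once. So $\mathcal S-H$ is negligible.

*Part (c).* Use Theorem A with $k=d+n+1$. Let $\mathcal S$ be one of the resulting closed sets, with $A$ and $R$ as in (3). Write $\tau_PK(x,p)=K(x,P+p)$, and fix $(\alpha_0,P_0)$.

Since $\tau_{P_0}E$ is dense in $\mathcal C$, there are a linear map $A':\mathbb R^k\to E$ and a compact neighbourhood $W$ of $(\alpha_0,P_0)$ such that
$$\|\tau_PA'\xi-A\xi\|_R\le|\xi|/2\qquad\text{for all }(\alpha,P)\in W,\ \xi\in\mathbb R^k.$$
The set
$$\mathcal B=\{K\in\mathcal C:\tau_P(H^\alpha+K)\in\mathcal S\text{ for some }(\alpha,P)\in W\}$$
is closed, because $W$ is compact.

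Let $K$ be admissible. Suppose that $K+A'\xi$ and $K+A'\xi'$ belong to $\mathcal B$, with parameters $(\alpha,P)$ and $(\alpha',P')$, and that $|\xi|,|\xi'|\le r$. By (3),
$$
\begin{aligned}
|\xi'-\xi|&\le\big\|\tau_{P'}(H^{\alpha'}+K+A'\xi')-\tau_P(H^\alpha+K+A'\xi)-A(\xi'-\xi)\big\|_R\\
&\le\tfrac12|\xi'-\xi|+\big\|\tau_{P'}(H^{\alpha'}+K+A'\xi)-\tau_P(H^\alpha+K+A'\xi)\big\|_R\\
&\le\tfrac12|\xi'-\xi|+C_{K,r}\,|(\alpha',P')-(\alpha,P)|.
\end{aligned}
$$
So $\{|\xi|\le r:K+A'\xi\in\mathcal B\}$ is a Lipschitz image of a subset of $\mathbb R^{d+n}$. It is null because $k>d+n$. Hence $\mathcal B$ is negligible. Countably many neighbourhoods $W$ cover $\mathbb R^{d+n}$, which completes the proof. ∎

## 7. Proof of Theorem C

Each $G_\lambda$ is coercive and has the same sign as $H-c$. So its ergodic constant is $0$, and its stationary solutions are the solutions of (2). Let $u^\lambda$ be the solution for $G_\lambda$ with initial datum $\phi\in X$. Write $T^\lambda_t$ and $\omega_\lambda$ for the corresponding semigroup and limit sets.

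Fix $\lambda>\mu\ge0$ and $r\in\mathbb R$, and put
$$a=e^{(\lambda-\mu)r},\qquad\beta=a\Gamma_\mu(r)-\Gamma_\lambda(r).$$
The function $y\mapsto a\Gamma_\mu(y)-\Gamma_\lambda(y)$ has derivative $e^{\mu y}(a-e^{(\lambda-\mu)y})$, so it is largest at $y=r$. Hence $aG_\mu\le G_\lambda+\beta$. It follows that $u^\mu(x,at)+\beta t$ is a supersolution for $G_\lambda$. Comparison gives
$$
u^\lambda(x,t)\le u^\mu\big(x,e^{(\lambda-\mu)r}t\big)+t\Big(e^{(\lambda-\mu)r}\Gamma_\mu(r)-\Gamma_\lambda(r)\Big). \tag{19}
$$

**(a)** Fix $s\ge0$, and choose $r$ so that $at=t+s$. As $t\to\infty$ we have $r=O(1/t)$ and $\beta=O(r^2)$. Thus
$$u^\lambda(\cdot,t)\le u^\mu(\cdot,t+s)+O(1/t).$$
Given $\chi\in\omega_\lambda(\phi)$, pass to a sequence of times along which $u^\lambda\to\chi$ and $u^\mu\to\psi\in\omega_\mu(\phi)$. Then $\chi\le T^\mu_s\psi$ for all $s\ge0$. By Lemma 1(a), $\chi$ lies below every element of $\omega_\mu(\phi)$. Therefore
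$$\limsup_{t\to\infty}u^\lambda(x,t)\le\liminf_{t\to\infty}u^\mu(x,t)\qquad\text{whenever }\lambda>\mu.$$

For fixed $\phi$ and $x$, the open intervals $\big(\liminf_tu^\lambda(x,t),\,\limsup_tu^\lambda(x,t)\big)$ are thus pairwise disjoint. Only countably many of them are nonempty.

Now let $\phi$ and $x$ range over countable dense sets. For $\lambda$ outside one countable set, $\omega_\lambda(\phi)$ is a single point for all these $\phi$. By (5), $G_\lambda$ is then convergent.

Since $e^{\lambda H}=e^{\lambda c}(1+\lambda G_\lambda)$, the statement for $e^{\lambda H}$ follows by rescaling time and subtracting a linear function of $t$. The statement for powers follows by replacing $H$ with $\log H$.

**(b)** Let $\phi$ be Lipschitz and $\lambda,\mu\in[0,1]$. Comparison with $\phi\pm Ct$, and then with time translates, bounds $|\partial_tu^\lambda|$ uniformly in $\lambda$. Since $G_\lambda\ge H-c$, coercivity bounds $|Du^\lambda|$ uniformly as well. Another comparison gives $|u^\lambda-u^\mu|\le Ct|\lambda-\mu|$. So $(x,t,\lambda)\mapsto u^\lambda(x,t)$ is locally Lipschitz.

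Let $(x,t,\mu)$, with $t>0$ and $0<\mu<1$, be a point where this function is differentiable. Take $r=H(x,Du^\mu(x,t))-c$, so that $\partial_tu^\mu=-\Gamma_\mu(r)$. Both sides of (19) agree at $\lambda=\mu$. Differentiating from the right, with $r$ fixed, gives
$$
\partial_\mu u^\mu\le rt\,\partial_tu^\mu+t\big(r\Gamma_\mu(r)-\partial_\mu\Gamma_\mu(r)\big)=-t\int_0^rye^{\mu y}\,dy\le-\frac t2\,e^{\min H-c}\,r^2.
$$
The last step uses $r\ge\min H-c$ and $\min H-c\le0$.

By the theorems of Rademacher and Fubini, for almost every $(x,t)$ this inequality holds for almost every $\mu$. Integrate it over $[0,1]$. Comparison gives
$$v+\min(\phi-v)\le u^\mu\le v+\max(\phi-v)$$
for every $\mu$, so $u^0-u^1\le\operatorname{osc}(\phi-v)$. This proves (4).

**(c)** Take $n=1$, $H=|p+1|$ and $\phi=\delta\sin2\pi x$ with $0<2\pi\delta<1$. Then $c=1$, and $H-c=p$ for $p\ge-1$. There is $\kappa>0$ such that, if $\lambda\le1$ and $\lambda t\le\kappa$, the characteristics $x=y+te^{\lambda\phi'(y)}$ have not crossed by time $t$. In that case
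$$\int_{\mathbb T}|u^\lambda_x|^2\,dx=\int_{\mathbb T}|\phi'|^2\big(1+t\lambda\phi''e^{\lambda\phi'}\big)\,dy=\int_{\mathbb T}|\phi'|^2\,dy.$$
So for $t\ge\kappa$, the average in $x$ of the left side of (4) is at least $\kappa\|\phi'\|_{L^2}^2/t$.

Next let $\Lambda\subset(0,1]$ be countable. Choose a continuous function $\ell:\mathbb T\to[0,1]$ that equals each $\lambda\in\Lambda$ on some open interval $I_\lambda$. A staircase of Cantor type, followed by its reflection, has this property. Let $H$ be any continuous coercive function on $\mathbb T^2\times\mathbb R^2$ with
$$H(x,p)=\int_0^{p_1}\frac{dy}{1+\ell(x_2)y}\qquad\text{for }|p|\le1/2.$$
Then $H(x,0)=0$, so $c=0$. Also $G_\lambda(x,p)=p_1$ when $x_2\in I_\lambda$ and $|p|\le1/2$. Let $\chi\ne0$ be smooth, small in $C^1$, and supported in $I_\lambda$. Then $\chi(x_2)\sin2\pi(x_1-t)$ is a classical solution for $G_\lambda$ that does not converge. ∎

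## 8. Proof of Theorem D

We combine Lemma 2 with two known devices: convex combination with a stationary solution [3], and propagation of a maximum to all components [19, 11]. We need two standard facts.

First, for a convex Hamiltonian, a Lipschitz function that satisfies the subsolution inequality almost everywhere also satisfies it in the viscosity sense.

Second, let $w,u$ be Lipschitz. Suppose that near $(x_0,0)$ they are, respectively, a subsolution and a supersolution of the $i$-th equation of (6). If $w_i-u_i-\zeta(t)$ has a local maximum at $(x_0,0)$, and $\zeta$ is differentiable at $0$, then
$$
\zeta'(0)+(B(w-u))_i(x_0,0)\le0. \tag{20}
$$
To see this, replace $\zeta$ by a $C^1$ function touching it from above at $0$, and double the variables as in [13]. The gradients stay bounded, so the Hamiltonian terms cancel in the limit.

Suppose that $H\in\mathcal N$. By Lemma 2, choose $v$ and a fast limit set $\Omega$ of speed $L$. Fix $\phi\in\Omega$ and $\theta\in(0,1)$, and put
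$$u(\cdot,t)=T_t\phi\quad(t\in\mathbb R),\qquad w=\theta u+(1-\theta)v.$$
By convexity, $w$ is a subsolution of (6). Hence $\Delta(w(\cdot,t+s),u(\cdot,t))$ is nonincreasing in $t$. By Lemma 1(b), its value at $t+t_j$ tends to its value at $t$. So it is independent of $t$, and we call it $M(s)$. The function $M$ is Lipschitz. We show that $|M'|\le L/2$ almost everywhere.

Let $M$ be differentiable at $s$. Choose $x_0$ at which some component of $y=w(x_0,s)-u(x_0,0)$ equals $M(s)$. If $y_i=M(s)$, apply (20) to $w(\cdot,\cdot+s)$ and $u$, with $\zeta=0$. This gives
$$\sum_{j\ne i}|b_{ij}(x_0)|\,(y_i-y_j)\le0.$$
Every term is nonnegative. By irreducibility, all components of $y$ equal $M(s)$.

Now choose $i$ such that $H_i(x_0,\cdot)$ is strictly convex. By compactness and continuity, there are $\kappa>0$ and a neighbourhood $O$ of $x_0$ such that
$$h_i(x,\theta p+(1-\theta)p')\le\theta h_i(x,p)+(1-\theta)h_i(x,p')-\kappa$$
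whenever $x\in O$, $|p|,|p'|\le R$ and $|h_i(x,p)-h_i(x,p')|\ge L/4$.

For $a=\pm\min\{1/2,\kappa/L\}$, put
$$\tilde w(x,t)=w\big(x,s+(1+a)t\big)-\tfrac L2|a|t.$$
Let $q=\partial_tu_i$ and $z=(B(u-v))_i$, evaluated at $(x,s+(1+a)t)$. Almost everywhere we have $h_i(x,Du_i)=-q-z$ and $h_i(x,Dv_i)=0$. By (7), these two values differ by at least $L/4$ when $|q|>L/2$. So almost everywhere in $O\times\mathbb R$,
$$\partial_t\tilde w_i+h_i(x,D\tilde w_i)+(B(\tilde w-v))_i\le\theta aq-\tfrac L2|a|-\kappa\mathbf 1_{\{|q|>L/2\}}\le0.$$
Thus $\tilde w$ is a subsolution of the $i$-th equation there. Moreover,
$$\tilde w_i(x,t)-u_i(x,t)\le M(s+at)-\tfrac L2|a|t,$$
with equality at $(x_0,0)$. At that point $B(\tilde w-u)=B(x_0)y=0$. Hence (20) gives $aM'(s)\le\frac L2|a|$. Using both signs of $a$, we get $|M'(s)|\le L/2$.

Finally, let $\theta\to1$. Then $M(s)\to\Delta(T_s\phi,\phi)$, so this function of $s$ is $L/2$-Lipschitz. It vanishes at $s=0$. As in Lemma 3, it follows that $\|T_s\phi-\phi\|\le\frac L2|s|$ for all $s$, which contradicts $L(\Omega)=L>0$. ∎
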